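\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{a4wide}
\usepackage{enumitem}
\usepackage[UKenglish]{babel}
\usepackage[breaklinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newenvironment{proofclaim}[1][Proof of Claim]{\begin{proof}[#1]}{\end{proof}}

\newcommand{\eps}{\varepsilon}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\cD}{\mathcal{D}}

\title{Partitioning every large $2$-edge-coloured complete $k$-graph into two monochromatic tight cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A \emph{$k$-uniform tight cycle} consists of cyclically ordered vertices, any $k$ consecutive of which form an edge. We prove that for $k\ge3$ and large~$n$, the vertex set of every red-blue edge-coloured complete $k$-graph on~$n$ vertices can be partitioned into two monochromatic tight cycles. If $k$ divides~$n$, then one cycle can be taken red and the other blue. In particular, a red and a blue tight cycle that are vertex-disjoint can cover all but at most $k-1$ vertices, which confirms a conjecture of Pfenninger. We also obtain a partition into a red and a blue tight path, which confirms a conjecture of Stein for large~$n$.
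\end{abstract}

\section{Introduction}

Gerencs\'er and Gy\'arf\'as~\cite{GG} observed in 1967 that the vertices of a complete graph whose edges are coloured red and blue can be split into a red path and a blue path. Lehel conjectured that the same is true with cycles in place of paths, if the empty set, vertices and edges count as cycles. This was shown for large complete graphs by {\L}uczak, R\"odl and Szemer\'edi~\cite{LRS} and by Allen~\cite{Allen}, and in full by Bessy and Thomass\'e~\cite{BT}.

This paper is about the corresponding problem for \emph{$k$-graphs}, that is, hypergraphs in which all edges have size~$k$. A \emph{tight cycle} in a $k$-graph is a cyclic sequence of at least~$k$ distinct vertices in which any $k$ consecutive vertices form an edge. A \emph{tight path} is defined in the same way with a linear sequence. The empty set also counts as a tight cycle and as a tight path, in either colour.\footnote{It is customary to allow every set of at most $k$ vertices as a tight cycle of either colour. Our upper bounds do not need this, and our lower bound remains true if it is allowed.}

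Consider a $2$-edge-coloured complete $k$-graph on~$n$ vertices. Bustamante, Corsten, Frankl, Pokrovskiy and Skokan~\cite{BCFPS} proved that it can be partitioned into a number of monochromatic tight cycles that depends only on~$k$ (see also Bandyopadhyay and Lo~\cite{BL}). Sharper bounds are known if $o(n)$ vertices may be left uncovered. That a red and a blue tight cycle then suffice was shown by Bustamante, H\`an and Stein~\cite{BHS} for $k=3$ and by Lo and Pfenninger~\cite{LP1} for $k=4$. For general~$k$, Lo and Pfenninger~\cite{LP2} proved that $k$ monochromatic tight cycles suffice, and Pfenninger~\cite{Pf} reduced this to one red and one blue tight cycle. He conjectured~\cite[Section~7]{Pf} that the error term $o(n)$ can be replaced by a constant~$c_k$. It cannot be removed, since for each $k\ge3$ there are arbitrarily large colourings with no partition into a red and a blue tight cycle~\cite[Proposition~1.1]{LP1}.

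To our knowledge, exact results were available only for $k=3$. Garbe, Mycroft, Lang, Lo and Sanhueza-Matamala~\cite{GMLLS} showed for large~$n$ that one can take $c_3=2$, and that there is a partition into two monochromatic tight cycles if they may have the same colour. Answering a question of Gy\'arf\'as and S\'ark\"ozy~\cite{GS}, Stein~\cite{Stein} found a partition into a red and a blue tight path, and conjectured that one exists for all $k$ and~$n$.

We extend these three statements to every uniformity, for large~$n$.

\begin{theorem}\label{thm:main}
For every $k\ge3$ there exists an integer $n_0$ such that the following holds for every $2$-edge-coloured complete $k$-graph~$H$ on $n\ge n_0$ vertices.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $V(H)$ can be partitioned into two monochromatic tight cycles.
\item $H$ contains a red and a blue tight cycle that are vertex-disjoint and cover at least $k\lfloor n/k\rfloor$ vertices. In particular, they partition $V(H)$ if $k$ divides~$n$.
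\item $V(H)$ can be partitioned into a red and a blue tight path.
\end{enumerate}
\end{theorem}

Part~(i) is best possible: one cycle is not enough, and by the example in~\cite{LP1} we cannot ask for distinct colours. Part~(ii) proves Pfenninger's conjecture, with $c_k=k-1$ for large~$n$. The linear dependence on~$k$ cannot be improved in general.

\begin{proposition}\label{prop:lower}
For every prime $k\ge5$ there are arbitrarily large $2$-edge-coloured complete $k$-graphs in which any red and blue tight cycle that are vertex-disjoint leave at least $\lfloor k/3\rfloor$ vertices uncovered.
\end{proposition}

We now outline the proof of Theorem~\ref{thm:main}. We take a sequence of counterexamples and pass to its ultraproduct, where all error terms of order $o(n^k)$ disappear. As in~\cite{LP2,Pf}, we study the monochromatic tight components. We look for a red and a blue component that are adjacent and whose union has a perfect fractional matching in a robust sense, and such that one of the two allows closed walks of every length modulo~$k$. These are versions of the conditions of connectivity, space and aperiodicity that are familiar from work on tight Hamilton cycles~\cite{LS}. Given such a pair, the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS} yields a partition into a red and a blue tight cycle. Our absorbers lie on the boundary between the two components, and each of them can absorb any vertex, in one colour or the other.

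The main structural step is that such a pair exists unless the colouring is very special. Either it is almost monochromatic, or it is \emph{layered}: there is a vertex set~$X$ such that the colour of almost every edge~$e$ with $|e\cap X|$ close to its average value is given by the parity of $|e\cap X|$. For layered colourings we describe the two cycles explicitly, as words over a two-letter alphabet. It is only here that two cycles of the same colour can be needed.

Section~\ref{sec:prelim} introduces the ultraproduct and its tight components. Section~\ref{sec:structure} contains the structural lemma. The two outcomes are treated in Sections~\ref{sec:central} and~\ref{sec:layered}, and Section~\ref{sec:end} completes the proofs.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basics}

Throughout, $k\ge3$ is fixed and $[m]=\{1,\dots,m\}$. We write $S+v$ and $S-v$ for $S\cup\{v\}$ and $S\setminus\{v\}$. The notation $a\ll b$ means that $a>0$ is sufficiently small in terms of~$b$ (and~$k$). If $y$ is a real function on the vertices and $x$ is a set or tuple of vertices, then $y(x)$ is the sum of $y$ over~$x$. When a vertex set~$X$ has been specified, the \emph{type} of a set or tuple is the number of its vertices in~$X$. A \emph{window} of a linear or cyclic sequence consists of $k$ consecutive positions.

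Two edges are \emph{adjacent} if they share at least $k-1$ vertices. A \emph{tight pseudo-walk} is a sequence of edges in which consecutive edges are adjacent. A \emph{monochromatic tight component} is a maximal set of edges of one colour, any two of which are joined by a tight pseudo-walk in that colour.

Let $D\subseteq V^r$, where $|V|=n$. A \emph{$t$-box in~$D$} is a sequence $(T_1,\dots,T_r)$ of $t$-tuples of vertices, its \emph{parts}, with $T_1\times\dots\times T_r\subseteq D$. The elements of this product are its \emph{transversals}. We also view a $2$-box as a pair $(x,x')$ of $r$-tuples. For $r=k$, every window of the concatenation $xx'$ is then a transversal, up to order. Applying Jensen's inequality $r$ times gives the following standard bound, which goes back to Erd\H{o}s~\cite{Erdos}.
\begin{equation}\label{eq:box}
\text{If $|D|\ge\alpha n^r$, then there are at least $\alpha^{t^r}n^{rt}$ $t$-boxes in~$D$.}
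\end{equation}
Only $O(n^{rt-1})$ of these have a repeated vertex.

\begin{proposition}\label{prop:chain}
Let $1/n\ll\beta\ll\alpha,1/r,1/t$, let $|V|=n$ and let $D\subseteq V^r$ with $|D|\ge\alpha n^r$. Then there is a sequence of $\lceil\beta n\rceil$ $t$-boxes, with no vertex repeated, such that any two consecutive ones together form a $2t$-box in~$D$.
\end{proposition}

\begin{proof}
Join two $t$-boxes if together they form a $2t$-box in $D$ without repeated vertices. By~\eqref{eq:box}, this graph has a subgraph of minimum degree at least $\alpha^{(2t)^r}n^{rt}/3$. Each vertex of $V$ lies in at most $rtn^{rt-1}$ boxes, so the sequence can be chosen greedily in this subgraph.
\end{proof}

We use the local lemma for random bijections of Lu and Sz\'ekely~\cite{LuSz}. The following form is obtained from~\cite[Theorem~1.1]{HS} by giving each event a weight equal to twice its probability.

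\begin{theorem}\label{thm:LLL}
Choose finitely many bijections between finite sets independently and uniformly at random. Consider a family of events, each of which prescribes the images of some elements. Call two events related if they involve a common element of the domain or of the range of one of the bijections. If, for each event, the probabilities of the events related to it (including itself) sum to at most $1/4$, then with positive probability no event occurs.
\end{theorem}

\subsection{Ultraproducts}

From now until the end of Section~\ref{sec:layered}, we fix $2$-edge-coloured complete $k$-graphs $H_1,H_2,\dots$ with $n_\nu=|V(H_\nu)|\to\infty$, and a non-principal ultrafilter on~$\mathbb N$. A statement holds \emph{for most~$\nu$} if it holds on a member of the ultrafilter. We recall some standard facts, for which we refer to Elek and Szegedy~\cite{ES}.

Let $\bV$ be the ultraproduct of the sets $V(H_\nu)$. A set $D\subseteq\bV^r$ is \emph{internal} if it is the ultraproduct of sets $D_\nu\subseteq V(H_\nu)^r$, and then $\mu(D)$ is the ultralimit of $|D_\nu|/n_\nu^r$. This extends to a probability measure $\mu$ on the $\sigma$-algebra generated by the internal subsets of~$\bV^r$, whose members we call \emph{measurable}. The measure is invariant under permuting coordinates and has the following properties.
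\begin{enumerate}[label=(U\arabic*)]
\item Every measurable set differs from an internal set by a null set. Every measurable function $\bV\to[a,b]$ agrees almost everywhere with an ultralimit of functions $V(H_\nu)\to[a,b]$, and its integral is the ultralimit of their averages.
\item If $D\subseteq\bV^{r+s}$ is measurable, then so are the sections $D_x=\{z\in\bV^s:(x,z)\in D\}$ and the function $x\mapsto\mu(D_x)$, and $\mu(D)=\int\mu(D_x)\,d\mu(x)$.
\item Suppose that for each $m$ and most $\nu$, some object associated with $H_\nu$ has the properties $P_1,\dots,P_m$. Then one object can be chosen for each $\nu$ so that, for each~$m$, the chosen object has property $P_m$ for most~$\nu$.
\end{enumerate}
The red and the blue ordered edges give two internal subsets of $\bV^k$ whose union has measure~$1$. We call this the \emph{limit colouring}.

By \eqref{eq:box} and (U1), if $\mu(D)>0$, then the $t$-boxes in $D$ have positive measure. Applying this to the set of exceptions, we see that
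\begin{equation}\label{eq:twin}
\mu\{x':(x,x')\text{ is a $2$-box in }D\}>0\quad\text{for almost every }x\in D.
\end{equation}

\subsection{Tight components in the limit}

To control the lengths of cycles modulo~$k$, we work with ordered edges. For finite hypergraphs this point of view was developed by Sankar~\cite{Sankar}, following Kam\v{c}ev, Letzter and Pokrovskiy~\cite{KLP}.

Let $x[i\to v]$ be the tuple obtained from $x$ by replacing its $i$-th entry by~$v$. A measurable set $A\subseteq\bV^k$ is \emph{closed} if the following holds for each $i\in[k]$ and almost every $(x,v)$: if $x$ and $x[i\to v]$ have the same colour, then both or neither lie in~$A$. The closed sets form a $\sigma$-algebra which contains the two colours. A \emph{class} is a closed set of positive measure with no closed subset of smaller positive measure. Up to null sets, each class is monochromatic, and two classes are equal or disjoint.

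\begin{proposition}
There is a partition of $\bV^k$ into countably many classes.
\end{proposition}

\begin{proof}
Let $\rho(x)$ be the measure of the set of $x'$ for which $(x,x')$ is a monochromatic $2$-box. By~\eqref{eq:twin}, $\rho>0$ almost everywhere. Changing one coordinate at a time shows that $\rho(x)\le\mu(A)$ for almost every $x$ in a closed set~$A$. The classes are the atoms of the $\sigma$-algebra of closed sets. For each $\delta>0$, its non-atomic part is a finite union of closed sets of measure at most~$\delta$. Hence $\rho=0$ almost everywhere on this part, and so it is null.
\end{proof}

We fix such a partition. Any two tuples in a class can typically be joined by many tight paths.

\begin{lemma}\label{lem:connect}
Let $A$ be a class of colour~$\chi$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For almost every $(x,x')\in A\times A$ and all large~$L$, the set of $z\in\bV^{kL}$ for which $xzx'$ is a tight path of colour $\chi$ has positive measure.
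\item For every $\eta>0$ there are $\delta>0$, $L\in\mathbb N$ and an internal set $A'$ of tuples of colour $\chi$ with $\mu(A\setminus A')\le\eta$ such that the following holds for most~$\nu$. For all disjoint $x,x'\in A'_\nu$, there are at least $\delta n_\nu^{kL}$ sequences $z$ of $kL$ vertices for which $xzx'$ is a tight path of colour $\chi$ in~$H_\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $x\to x'$ if all windows of $xx'$ have colour~$\chi$. For a measurable set $Z$ of tuples of colour~$\chi$, let $Z^+$ be the set of $x'$ with $\mu\{x\in Z:x\to x'\}>0$. By (U2), the pairs $(x,x'')$ with $x\in Z$, $x''\notin Z^+$ and $x\to x''$ form a null set~$N$. Every $2$-box in $Z\setminus Z^+$ lies in~$N$, so $Z\setminus Z^+$ is null. Now fix $i\in[k]$, and let $D$ be the set of $(x,v)$ such that $x\in Z$, and $x[i\to v]$ has colour $\chi$ but is not in~$Z^+$. If $((x,v),(x',v'))$ is a $2$-box in~$D$, then $(x,x'[i\to v'])\in N$. So $D$ is null as well.

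Thus the sets $Z,Z^+,Z^{++},\dots$ increase up to null sets, and their union is closed. If $Z\subseteq A$ has positive measure, then this union contains almost all of~$A$. By~\eqref{eq:twin}, for almost every $x\in A$ we may take $Z=\{x'\in A:x\to x'\}$. This proves~(a).

By (a), there are $L_0$ and $\delta_0>0$ such that, outside a set of pairs of measure $\eta\mu(A)/10$, every pair in $A\times A$ is joined by a set of $z\in\bV^{kL_0}$ of measure at least $2\delta_0$. Represent $A$ by sets $A_\nu$ of ordered edges of colour~$\chi$. Say that $x$ \emph{reaches} $x'$ if at least $\delta_0n_\nu^{kL_0}$ sequences $z$ join $x$ to~$x'$ in~$H_\nu$. Let $A'_\nu$ consist of those $x\in A_\nu$ that reach at least two thirds of $A_\nu$ and are reached by at least two thirds of~$A_\nu$. Markov's inequality gives $\mu(A\setminus A')\le\eta$. For $x,x'\in A'_\nu$, at least $|A_\nu|/3$ tuples are reached by $x$ and reach~$x'$. Concatenating paths and discarding sequences with repeated vertices gives (b) with $L=2L_0+1$.
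\end{proof}

Permuting the coordinates maps classes to classes, up to null sets. A \emph{component} is the union of a class and all its images. It is \emph{symmetric} if it consists of a single class. A red component $R$ and a blue component $B$ are \emph{adjacent} if
\[
\mu\{(s,u,w)\in\bV^{k-1}\times\bV\times\bV:(s,u)\in R,\ (s,w)\in B\}>0.
\]
A \emph{barrier} for an adjacent pair $(R,B)$ is a bounded measurable function $y\colon\bV\to\mathbb R$ with $\int y=0$ and $\int y^2=1$ such that $y(x)\le0$ for almost every $x\in R\cup B$. An adjacent pair is \emph{central} if it has no barrier. For every other adjacent pair we fix one barrier.

To avoid dealing with null sets, we pass to a countable sample of~$\bV$. Start with the two colours, the classes, the exceptional null sets of Lemma~\ref{lem:connect}(a), and the sets $\{v:y(v)>q\}$ for the fixed barriers $y$ and rational~$q$. Close this family under complements, finite unions, permuting coordinates, taking products with~$\bV$, and the operation $D\mapsto\{x:\mu(D_x)>0\}$. We call the countably many resulting sets \emph{definable}.

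\begin{proposition}\label{prop:generic}
There is a countably infinite set $U\subseteq\bV$ such that the following holds for every definable $D\subseteq\bV^{r+s}$, where $r\ge0$ and $s\ge1$, and every $r$-tuple $x$ of distinct elements of~$U$. We have $\mu(D_x)>0$ if and only if $D_x$ contains a tuple of distinct elements of $U\setminus x$.
\end{proposition}

\begin{proof}
Call a set \emph{safe} if no tuple of distinct elements of it lies in a definable null set. If $F$ is finite and safe, $x$ is a tuple from $F$ and $N$ is a definable null set, then $N_x$ is null, because $\{x':\mu(N_{x'})>0\}$ is a definable null set. Hence $F\cup z$ is safe for almost every $z\in\bV^s$. Starting from the empty set, we can therefore treat the countably many sections $D_x$ of positive measure one after another as they arise, and add a new tuple from each while keeping the set safe. The converse holds because $\{(x,z)\in D:\mu(D_x)=0\}$ is a definable null set.
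\end{proof}

Let $G$ be the $2$-edge-coloured complete $k$-graph that the limit colouring induces on~$U$. A \emph{walk} in $G$ is a sequence of ordered edges of one colour in which consecutive members differ in one coordinate. By adding dummy parameters in Proposition~\ref{prop:generic}, we see that a section of positive measure contains infinitely many disjoint tuples from~$U$. This has the following consequences.
\begin{enumerate}[label=(G\arabic*)]
\item A $(k-1)$-set that lies in an edge of $G$ of some colour lies in infinitely many edges of that colour.
\item Every class contains an ordered edge of~$G$, and two ordered edges of $G$ lie in the same class if and only if they are joined by a walk. Hence the components correspond to the monochromatic tight components of~$G$, and we identify them. A red and a blue component are adjacent if and only if they contain adjacent edges of~$G$.
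\item If $y$ is the fixed barrier for $(R,B)$, then $y(e)\le0$ for all edges $e$ of $G$ in $R\cup B$. If $y,z$ are fixed barriers and $K\subseteq\mathbb R^2$ is the support of the distribution of $(y,z)$, then $(y(v),z(v))\in K$ for all $v\in U$, and each open set meeting $K$ contains this point for infinitely many $v\in U$.
\end{enumerate}
For (G2), note that a tight path $xzx'$ as in Lemma~\ref{lem:connect}(a) gives a walk from $x$ to~$x'$, by overwriting the coordinates in cyclic order. Intersecting tuples are joined via a third one.

\section{The structure of the monochromatic tight components}\label{sec:structure}

Let $\chi_j$ be red for even $j$ and blue for odd~$j$. The limit colouring is \emph{almost monochromatic} if one colour is null. It is \emph{layered} if, possibly after exchanging the colours, there is a measurable set $X\subseteq\bV$ such that $\tau=k\mu(X)$ satisfies $1\le\tau\le k-1$ and, for each integer $j$ with $|j-\tau|<2$, almost every tuple of type $j$ has colour~$\chi_j$. In this section we prove the following lemma.

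\begin{lemma}\label{lem:structure}
The limit colouring is almost monochromatic, or it is layered, or it has a central pair $(R,B)$ in which at least one of $R$ and $B$ is symmetric.
\end{lemma}

The proof has two independent halves. If there is no central pair, then two barriers point in opposite directions from a single component, and this forces a layered colouring with $\tau$ an integer. If there is a central pair but neither component is symmetric, then a local argument recovers the set~$X$ from the colours at a single $(k-1)$-set.

Let $\mathcal T$ be the graph whose vertices are the components and whose edges are the adjacent pairs. The next proposition is a version of the structural lemma of Lo and Pfenninger~\cite[Lemma~3.6]{LP2}. As $G$ is complete, it has a short proof.

\begin{proposition}\label{prop:tree}
The graph $\mathcal T$ is a tree of diameter at most~$k$.
\end{proposition}

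\begin{proof}
Any two edges of $G$ are joined by a tight pseudo-walk with at most $k$ steps, so $\mathcal T$ is connected and has diameter at most~$k$. Fix an adjacent pair $(R,B)$, and call a step between two adjacent edges a \emph{crossing} if one edge is in $R$ and the other is in~$B$. A cycle in $\mathcal T$ through $RB$ would give a closed tight pseudo-walk with exactly one crossing. So it suffices to show that every closed tight pseudo-walk $e_1\dots e_m$ has an even number of crossings.

This is true for three pairwise adjacent edges, because if two of them form a crossing, then the third is in $R\cup B$. In general we use induction on the number of vertices of $G$ involved. We may assume that consecutive edges are distinct and that some vertex $v$ lies in some but not all of the edges. Let $e_p,\dots,e_q$ be a maximal stretch of edges containing~$v$. Put $f_{p-1}=e_{p-1}$, $f_q=e_{q+1}$, and $f_h=(e_h\cup e_{h+1})-v$ for $p\le h<q$. Each of the triples $f_{h-1},e_h,f_h$ (for $p\le h\le q$) and $e_h,f_h,e_{h+1}$ (for $p\le h<q$) is pairwise adjacent. Hence replacing the stretch by $f_p,\dots,f_{q-1}$ preserves the parity of the number of crossings. Doing this for all stretches removes $v$ and introduces no new vertex.
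\end{proof}

Next we determine the adjacent pairs in which neither component is symmetric.

\begin{lemma}\label{lem:blocks}
Let $R$ be a red and $B$ a blue component that are adjacent and not symmetric. Then there are a $(k-1)$-set $S\subseteq U$, an integer $i\in[k-2]$ and a partition $U=X\cup Y$ into infinite sets, with $X\setminus S=\{v\in U\setminus S:S+v\text{ is blue}\}$, such that the following holds in~$G$. The edges of $R$ are those of type~$i$, the edges of $B$ are those of type $i+1$, all edges of type $i-1$ are blue and all edges of type $i+2$ are red.
\end{lemma}

\begin{proof}
Call two vertices of an edge $e$ equivalent if exchanging them in an ordering of $e$ does not change its class. This does not depend on the ordering and is an equivalence relation. We call its equivalence classes the \emph{blocks} of~$e$. Every edge of $R\cup B$ has at least two blocks, since $R$ and $B$ are not symmetric. For $v\notin e$, let $I(e,v)$ be the set of $x\in e$ for which $e-x+v$ has the same colour as~$e$. We use two facts.
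\begin{enumerate}[label=(B\arabic*)]
\item If $e$ and $e-x+v$ have the same colour, then the blocks of $e-x+v$ are obtained from those of $e$ by replacing $x$ by~$v$.
\item The set $I(e,v)$ lies in a single block of~$e$.
\end{enumerate}
The first is immediate from (G2). For the second, if $x,x'\in I(e,v)$ are distinct, then $(x,x',\dots)$, $(v,x',\dots)$, $(v,x,\dots)$, $(x',x,\dots)$ is a walk.

Call a $(k-1)$-set \emph{mixed} if it lies in an edge of $R$ and in an edge of~$B$. All edges containing a mixed set are in $R\cup B$.

\begin{claim}\label{cl:one}
Every mixed set $S$ has a partition into non-empty sets $S_1,S_2$ such that each red edge $S+u$ has blocks $S_1$ and $S_2+u$, and each blue edge $S+w$ has blocks $S_1+w$ and~$S_2$.
\end{claim}

\begin{proofclaim}
Let $e=S+u$ be red, let $S_2+u$ be the block of $u$ in~$e$, and let $S_1=S\setminus S_2$, which is non-empty. Let $x\in S_1$. By (G1), there are distinct $x',x''\notin e$ such that $e'=e-x+x'$ and $e-x+x''$ are red. As $x\in I(e,x')$, (B2) shows that
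\begin{equation}\label{eq:blue}
e-s+x'\text{ is blue for all }s\in S_2+u.
\end{equation}
In particular $f=S+x'$ is blue, and similarly so is $S+x''$. Moreover $x'\in I(e',x'')$, and $x'$ and $u$ lie in different blocks of $e'$ by (B1). So $e'-u+x''=f-x+x''$ is blue. Hence $x,x'\in I(f,x'')$, and $x$ lies in the block of $x'$ in~$f$. Since $x\in S_1$ was arbitrary, (B1) shows that $S_1+w$ lies in one block of each blue edge $S+w$.

By~\eqref{eq:blue} we also have $S_2\subseteq I(f,u)$, so $S_2$ lies in one block of~$f$, and thus of each blue edge $S+w$. As these edges have at least two blocks, $S_2\neq\varnothing$ and their blocks are $S_1+w$ and~$S_2$. The same argument with the colours exchanged gives the blocks of the red edges.
\end{proofclaim}

\begin{claim}\label{cl:two}
Let $S$ be mixed, let $S+u$ be red and let $S+w$ be blue. Then $S-s+u+w$ is red for $s\in S_1$ and blue for $s\in S_2$.
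\end{claim}

\begin{proofclaim}
Let $T$ be the set of $s\in S$ for which this edge is red. Then $T=I(S+u,w)$ and $S\setminus T=I(S+w,u)$. By (B2), each of these two sets lies in $S_1$ or in~$S_2$, so $T\in\{S_1,S_2\}$. Suppose that $T=S_2$. Take $s\in S_1$ and put $S'=S-s+u$. Then $S'+s\in R$ and $S'+w\in B$, so $S'$ is mixed. The blocks of $S'+s=S+u$ show that $S'_1=S_2+u$. By Claim~\ref{cl:one}, $S_2+u$ therefore lies in one block of $S'+w$. However, $S'+w$ arises from $S+w$ by replacing $s$ by~$u$, so by (B1) its blocks are $S_1-s+u+w$ and~$S_2$. This is a contradiction.
\end{proofclaim}

For a mixed set~$S$, let $X_S=S_1\cup\{w\notin S:S+w\text{ is blue}\}$ and $Y_S=U\setminus X_S$. Both are infinite by (G1). Let $s\in S_1$ and $w\in X_S\setminus S$, and put $S'=S-s+w$. Then $S'+s\in B$, and Claim~\ref{cl:two} gives $S'+u\in R$ for all $u\in Y_S\setminus S$. So $S'$ is mixed, and the blocks of $S'+s=S+w$ show that $S'_1=S_1-s+w$ and $S'_2=S_2$. Thus $Y_S\subseteq Y_{S'}$. Exchanging the roles of $S$ and $S'$ gives $Y_S=Y_{S'}$. In the same way, the partition is unchanged if a vertex of $S_2$ is replaced by a vertex of $Y_S\setminus S$.

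Now fix a mixed set $S$ and put $X=X_S$, $Y=Y_S$ and $i=|S_1|$. By the above, every $(k-1)$-set of type $i$ is mixed and gives the same partition. Hence all edges of type $i$ lie in~$R$, all edges of type $i+1$ lie in~$B$, and each such edge $e$ has blocks $e\cap X$ and $e\cap Y$. An edge of type $i-1$ has the form $e-x+v$, where $e$ has type~$i$, $x\in X$ and $v\in Y$. Since $I(e,v)\supseteq e\cap Y\ne\varnothing$, (B2) gives $x\notin I(e,v)$, so the edge is blue. Similarly all edges of type $i+2$ are red. Finally, the types of adjacent edges differ by at most~$1$, so $R$ and $B$ contain no further edges.
\end{proof}

\subsection{\texorpdfstring{Proof of Lemma~\ref{lem:structure}}{Proof of the structural lemma}}

\begin{proof}[Proof of Lemma~\ref{lem:structure}]
We may assume that both colours have positive measure, so $\mathcal T$ has an edge.

\medskip\noindent\textbf{Case A: there is a central pair $(R,B)$.}
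We may assume that neither component is symmetric. Take $S$ and $i$ from Lemma~\ref{lem:blocks}, and now let $X$ be the set of all $v\in\bV$ for which $S+v$ is blue. By Proposition~\ref{prop:generic}, with the vertices of $S$ as parameters, we have $0<\mu(X)<1$, and the conclusions of Lemma~\ref{lem:blocks} about types hold for almost all tuples. Let $\tau=k\mu(X)$. If $\tau\ge i+1$ or $\tau\le i$, then a multiple of $1_X-\mu(X)$ is a barrier for $(R,B)$. Hence $i<\tau<i+1$, and the colouring is layered.

\medskip\noindent\textbf{Case B: every adjacent pair has a barrier.}
For a fixed barrier~$y$, let $P(y)$ be the set of edges $e$ of $G$ with $y(e)>0$. It is non-empty by (G3). Any $e,e'\in P(y)$ are joined by a tight pseudo-walk in $P(y)$, since from either we can move to the $k$ vertices of $e\cup e'$ with the largest values without decreasing~$y$. So if $y$ belongs to $(R,B)$, then the components meeting $P(y)$ form a subtree of $\mathcal T$ that avoids $R$ and~$B$. Orient the edge $RB$ towards this subtree.

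As $\mathcal T$ is a tree of bounded diameter, it has a sink~$C$. We call the connected components of $\mathcal T-C$ \emph{branches}. Let $y$ be the barrier of any edge at~$C$. Then $P(y)$ lies in a single branch. Let $z$ be the barrier of the edge from $C$ to this branch. Then $P(z)$ lies in a different branch. In particular,
\begin{equation}\label{eq:apart}
\text{no edge of $P(y)$ is adjacent to an edge of $P(z)$.}
\end{equation}

\begin{claim}
We have $z=-y$ almost everywhere.
\end{claim}

\begin{proofclaim}
Otherwise $\int yz>-1$. For small $\theta>0$, both $y$ and $z$ then have positive mean under the probability density $1+\theta(y+z)$. So some convex combination of points in the support of $(y,z)$ has two positive coordinates. By (G3), there are a finite set $Q\subseteq U$ and a vector $\lambda\in[0,1]^Q$ with
\[
\sum_{v\in Q}\lambda_v=k,\qquad\sum_{v\in Q}\lambda_vy(v)>0,\qquad\sum_{v\in Q}\lambda_vz(v)>0.
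\]
Keeping these three sums fixed, we may take $\lambda$ to be a vertex of the resulting polytope. Then at most three of its coordinates are not integers, and these sum to $0$, $1$ or~$2$. In each case $\lambda$ is a convex combination of the indicator vectors of pairwise adjacent edges. One of these edges is in $P(y)$ and one is in $P(z)$, contradicting~\eqref{eq:apart}.
\end{proofclaim}

Let $K\subseteq\mathbb R$ be the support of~$y$, and let $m<0<M$ be its extreme points. By \eqref{eq:apart} and (G3), no sum of $k-1$ points of $K$ (repetitions allowed) lies in the open interval $(-M,-m)$. Consider the sums $s_j=jM+(k-1-j)m$ for $0\le j\le k-1$. They increase in steps of $M-m$, which is the length of that interval, and $s_0<0<s_{k-1}$. Hence $s_{i-1}=-M$ for some $i\in[k-1]$. If $K$ had a point strictly between $m$ and~$M$, then using it in place of one summand $m$ of $s_{i-1}$ would give a forbidden sum. So $K=\{m,M\}$ and $iM+(k-i)m=0$.

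Put $X=\{v:y(v)>0\}$. Since $\int y=0$, we have $k\mu(X)=i$. Moreover, $P(y)$ and $P(z)$ consist of the edges of type greater than $i$ and less than~$i$, respectively. Each edge of type $i$ is adjacent to edges in two different branches, so it lies in~$C$. Each edge of type $i\pm1$ is adjacent to an edge of $C$ but is not in~$C$, so it has the other colour. By Proposition~\ref{prop:generic}, the same is true for almost all tuples, and the colouring is layered.
\end{proof}

\section{A partition from a central pair}\label{sec:central}

Here we deal with the last outcome of Lemma~\ref{lem:structure}.

\begin{lemma}\label{lem:central}
Let $(R,B)$ be a central pair in which $R$ or $B$ is symmetric. Then, for most~$\nu$, $V(H_\nu)$ can be partitioned into a red and a blue tight cycle.
\end{lemma}

By (U1) we can represent $R$ and $B$ by sets $R_\nu$ and $B_\nu$ of ordered edges of~$H_\nu$. We first show that $R_\nu\cup B_\nu$ has no small fractional vertex cover, even after we delete a few vertices and edges.

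\begin{proposition}\label{prop:cover}
Let $(R,B)$ be central. There is $\gamma>0$ such that for every $\xi>0$ there is $\eta>0$ for which the following holds for most~$\nu$, where $n=n_\nu$. If $W\subseteq V(H_\nu)$ with $|W|\le\gamma n$ and $c\colon V(H_\nu)\to[0,1]$ satisfies $k\sum_{v\notin W}c(v)\le n-|W|-\xi n$, then at least $\eta n^k$ tuples $x\in R_\nu\cup B_\nu$ avoid $W$ and have $c(x)<1$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the set of $s\in\bV^{k-1}$ for which both sections $R_s$ and $B_s$ have positive measure, and let $\sigma=\mu(\Sigma)>0$. Since $R$ and $B$ are closed, $(s,v)\in R\cup B$ for almost every $s\in\Sigma$ and almost every~$v$.

Suppose that the statement fails for some $\gamma<\sigma/(2k)$. By (U3), there are $W\subseteq\bV$ with $\mu(W)\le\gamma$ and $c\colon\bV\to[0,1]$ such that the mean $\bar c$ of $c$ on $\bV\setminus W$ is less than $1/k$, while $c(x)\ge1$ for almost every $x\in R\cup B$ avoiding~$W$. Put $y_0=\bar c-c$ outside $W$ and $y_0=0$ on~$W$. Then $\int y_0=0$, and $y_0(x)<0$ for almost every $x\in R\cup B$ avoiding~$W$. These tuples have positive measure, so $y_0$ is not almost everywhere zero, and we may rescale it to have essential supremum~$1$.

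Now $y_0(s)\le-1$ for almost every $s\in\Sigma$ avoiding~$W$, and these $s$ have measure at least $\sigma/2$. So the positive and negative parts of $y_0$ satisfy $\int y_0^+=\int y_0^-\ge\sigma/(2k)$. The function $y=\max(y_0,-k)$ takes values in $[-k,1]$ almost everywhere, and
\[
\int y\ge0,\qquad\int y^+\ge\frac{\sigma}{2k},\qquad\mu\{x\in R\cup B:y(x)>0\}\le k\gamma.
\]
If this happens for arbitrarily small~$\gamma$, then (U1) and (U3) give a function $y\colon\bV\to[-k,1]$ that satisfies these three inequalities with $\gamma=0$. It is not almost everywhere constant, so a positive multiple of $y-\int y$ is a barrier. This contradicts the centrality of $(R,B)$.
\end{proof}

\subsection{\texorpdfstring{Proof of Lemma~\ref{lem:central}}{Proof of the absorbing lemma}}

\begin{proof}[Proof of Lemma~\ref{lem:central}]
Assume without loss of generality that $R$ is symmetric, so that it is a class. Choose a class $A\subseteq B$ for which $\{(s,u,w):(s,u)\in R,\ (s,w)\in A\}$ has positive measure, say~$2\alpha$. By~\eqref{eq:box}, we can fix $t$ such that every $2$-colouring of a product of $k-1$ disjoint sets of size $2t+1$ has a monochromatic $2$-box without repeated vertices. Take $\gamma\le1/4$ from Proposition~\ref{prop:cover} and let
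\[
\eta'\ll\eps\ll d\ll\eta\ll\xi\ll\beta\ll\gamma,\alpha,1/t.
\]
Apply Lemma~\ref{lem:connect}(b) with $\eta'$ to $R$ and to~$A$, to get $R'$ and~$A'$. We work in $H=H_\nu$ for most~$\nu$, write $V=V(H)$ and $n=|V|$, and keep the names $R'$ and $A'$ for the finite sets. Implicit constants may depend on all the parameters above. A red (blue) tight path is \emph{good} if its first $k$ vertices and its last $k$ vertices form tuples in $R'$ (in~$A'$).

\medskip\noindent\textbf{Step 1: a reservoir.}
Include each vertex in a set $Q$ independently with probability~$\xi$. By McDiarmid's inequality and a union bound, we can choose $Q$ so that $|Q|\le2\xi n$ and the following holds. Any two disjoint tuples in $R'$ are joined by $\Omega(n^{kL})$ red tight paths whose $kL$ inner vertices lie in~$Q$, where $L$ is the constant from Lemma~\ref{lem:connect}(b). The same holds for $A'$ in blue, with its own constant~$L$. Consequently, any bounded number of disjoint good paths of one colour outside $Q$ can be joined greedily into a tight cycle through~$Q$, avoiding any bounded set of vertices.\footnote{The two ends of each connection will be disjoint, because each cycle will contain a good path with at least $2k$ vertices.} The number of vertices used from $Q$ is a multiple of $k$ that depends only on the colour and the number of paths.

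\medskip\noindent\textbf{Step 2: a path that corrects the length.}
Let $0\le r<k$ with $r\equiv n\pmod k$. Since $R$ is symmetric, at least $\alpha n^k$ tuples avoid $Q$ and have all their cyclic shifts in~$R'$. Take a $3$-box in this set with no repeated vertex, viewed as three $k$-tuples $x,x',x''$. Then $P_0=xx'x''_1\dots x''_r$ is a good red path on $2k+r$ vertices.

\medskip\noindent\textbf{Step 3: the absorbers.}
At least $\alpha n^{k+1}$ tuples $(s,u,w)$ avoid $Q\cup V(P_0)$ and satisfy $(s,u)\in R'$ and $(s,w)\in A'$. Proposition~\ref{prop:chain} gives $(2t+1)$-boxes $T_0,\dots,T_{m+1}$ in this set, where $m+2=\lceil\beta n\rceil$. A \emph{red piece} of such a box is a $k$-tuple $(s,u)$ that has one vertex in each of the parts $1,\dots,k$. A \emph{blue piece} $(s,w)$ uses part $k+1$ instead of part~$k$. From each of $T_0$ and $T_{m+1}$ keep only a red and a blue piece that are disjoint. For $h\in[m]$, keep the first $k-1$ parts of $T_h$ and $t$ vertices from each of the last two parts. Let $J$ be the set of vertices kept. Then $|J|+m=4k+mk(2t+1)$ is divisible by~$k$.

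\begin{claim}\label{cl:absorb}
For any set $\{v_1,\dots,v_m\}$ of $m$ vertices outside~$J$, the set $J\cup\{v_1,\dots,v_m\}$ can be partitioned into a red and a blue tight path that start with the kept pieces of $T_0$ and end with the kept pieces of $T_{m+1}$.
\end{claim}

\begin{proofclaim}
Let $h\in[m]$. By the choice of~$t$, there is a $2$-box $(s,s')$ in the first $k-1$ parts of $T_h$ all of whose transversals form edges of one colour with~$v_h$, say red. Partition the kept vertices of $T_h$ other than those in $s$ into $t$ red and $t$ blue pieces, so that one of the red pieces begins with~$s'$. List the pieces of each colour in any order, and insert $(s,v_h)$ directly before that red piece. If the colour is blue, proceed symmetrically. Now concatenate the red lists for $h=0,\dots,m+1$, and likewise the blue lists. A window containing $v_h$ consists of $v_h$ and a transversal of $(s,s')$. Every other window is, up to order, a piece of the box formed by two consecutive boxes. So all windows have the required colour.
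\end{proofclaim}

\noindent\textbf{Step 4: covering almost everything else.}
Let $W=Q\cup V(P_0)\cup J$, so $|W|\le\gamma n$. Let $F$ be the $k$-graph on $V\setminus W$ whose edges are the sets with an ordering in $R'\cup A'$. We apply the weak hypergraph regularity lemma~\cite{Chung} to~$F$. It partitions all but $O(1)$ of the vertices into $p$ clusters of equal size~$q$, where $1/\eps\le p=O(1)$, such that all but $\eps p^k$ of the $k$-sets of clusters are regular. Here \emph{regular} means that passing to subsets of size at least $\eps q$ changes the density of $F$ between these clusters by at most~$\eps$. Let $\mathcal R$ be the $k$-graph of regular $k$-sets of clusters with density at least~$d$.

Take a minimum fractional vertex cover of~$\mathcal R$. Give each vertex of $H$ the value $c(v)$ of its cluster, and $c(v)=0$ if it is in no cluster. At most $2dn^k$ edges $e$ of $F$ have $c(e)<1$. Since $B$ is the union of the images of~$A$, at most $3k!\eta'n^k$ tuples in $R_\nu\cup B_\nu$ have no reordering in $R'\cup A'$. Hence fewer than $\eta n^k$ tuples $x\in R_\nu\cup B_\nu$ avoid $W$ and have $c(x)<1$. By Proposition~\ref{prop:cover} and linear programming duality, $\mathcal R$ has a fractional matching $\varphi$ with
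\[
kq\sum_{E\in\mathcal R}\varphi(E)>n-|W|-\xi n.
\]

For each $E\in\mathcal R$ in turn, we cover $\lfloor(1-\eps)q\varphi(E)\rfloor$ new vertices from each cluster of $E$ by good paths. At every stage each cluster has at least $\eps q$ uncovered vertices. So, for some ordering of the clusters of~$E$, one of $R'$ and $A'$ contains $\Omega(n^k)$ tuples of uncovered vertices that respect this ordering. Proposition~\ref{prop:chain} with $1$-boxes gives a good path that is a concatenation of $\Omega(n)$ such tuples. We repeat this until the target is reached, shortening the last path if necessary. Altogether we obtain a family $\mathcal P$ of $O(1)$ disjoint good paths that cover all but at most $2\xi n$ vertices of $V\setminus W$. Each is a concatenation of tuples from $R'$ or of tuples from~$A'$.

\medskip\noindent\textbf{Step 5: closing the cycles.}
We will join $P_0$, the paths in $\mathcal P$ and the two paths of Claim~\ref{cl:absorb} into a red and a blue cycle through~$Q$. The ends of all these paths are known, and so is the number of vertices of $Q$ that will be used. Let $\ell$ be the number of vertices that would then lie outside $J$, $P_0$, the paths in $\mathcal P$ and the connections. We have $\ell\le4\xi n<m$ and
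\[
\ell\equiv n-|J|-r\equiv m\pmod k.
\]
The paths in $\mathcal P$ cover at least $n/2$ vertices. Delete $k$-tuples from their ends, keeping each path non-empty, until $\ell=m$. The paths remain good. Now make the connections, and apply Claim~\ref{cl:absorb} to the $m$ remaining vertices.
\end{proof}

\section{Almost monochromatic and layered colourings}\label{sec:layered}

It remains to treat the first two outcomes of Lemma~\ref{lem:structure}.

\begin{lemma}\label{lem:layered}
Suppose that the limit colouring is almost monochromatic or layered. Then for infinitely many~$\nu$, the set $V(H_\nu)$ has a partition into two monochromatic tight cycles, a partition into a red and a blue tight path and, if $k$ divides~$n_\nu$, a partition into a red and a blue tight cycle.
\end{lemma}

Only finitely many ultralimits will be used. We pass to a subsequence along which they are ordinary limits, write $H$, $V$ and $n$ for $H_\nu$, $V(H_\nu)$ and~$n_\nu$, and use asymptotic notation as $n\to\infty$.

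In both cases we will have a partition $V=X\cup Y$ with $|X|,|Y|=\Omega(n)$ and a set $\cD$ of $o(n^k)$ edges to be avoided. Choose $\eps=o(1)$ with $\eps>0$ and $|\cD|\le\eps^2n^k/2^k$. A set $I$ of at most $k$ vertices is \emph{bad} if it lies in more than $\eps n^{k-|I|}$ edges of~$\cD$. The empty set is not bad, and for each $r\in[k]$ there are at most $\eps n^r$ bad $r$-sets. A set is \emph{clean} if it has no bad subset. Thus a clean set contains no bad vertex and no edge of~$\cD$. For fixed~$s$, all but $o(n^s)$ sets of size $s$ are clean.

\begin{proposition}\label{prop:fill}
Consider one or two cyclic sequences, each of length at least~$k$, with $n$ positions in total. Suppose that $o(n)$ positions are occupied by distinct vertices, which include all bad vertices. Suppose that each other position is labelled $X$ or~$Y$, and that the number of labels $X$ equals the number of unplaced vertices of~$X$. If in every window with a labelled position the placed vertices form a clean set, then the unplaced vertices can be assigned to the positions, respecting the labels, so that no such window becomes an edge of~$\cD$.
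\end{proposition}

\begin{proof}
Assign the unplaced vertices of $X$ and of $Y$ by two independent random bijections. For each window with $p\ge1$ labelled positions, and each way of filling them that gives an edge of~$\cD$, consider the corresponding event. It has probability $O(n^{-p})$, and there are at most $k!\eps n^p$ events for this window. So the events involving a given position have total probability~$o(1)$.

Now fix an unplaced vertex~$u$. As $u$ is not bad, the events that involve $u$ and belong to windows with no placed vertex have total probability $n\cdot k!\eps n^{k-1}\cdot O(n^{-k})=o(1)$. There are $o(n)$ other windows, and each receives $u$ with probability $O(1/n)$, so they contribute $o(1)$ too. These bounds are uniform, so Theorem~\ref{thm:LLL} applies.
\end{proof}

\subsection{Almost monochromatic colourings}

\begin{proof}[Proof of Lemma~\ref{lem:layered} for almost monochromatic colourings]
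We find a partition into a red and a blue tight cycle, which gives all three statements. We may assume that there are $o(n^k)$ blue edges. Let $\cD$ be the set of these, and let $X\cup Y$ be any equipartition. Fix $\delta\ll1/k$, and let $z_1,\dots,z_m$ be the vertices that lie in fewer than $\delta n^{k-1}$ red edges. They are bad, so $m=o(n)$.

We first find a blue tight cycle on $km$ vertices whose bad vertices are exactly $z_1,\dots,z_m$. For $m\le1$ this is trivial. Otherwise take indices modulo~$m$. For each~$h$, the sequence $Sz_hS'$ is a blue tight path for all but a proportion $2k!\delta$ of the pairs $(S,S')$ of $(k-1)$-tuples. Call $S$ \emph{suitable for $h$} if each of $Sz_hS'$ and $S'z_{h-1}S$ is a blue tight path for at least nine tenths of all~$S'$. At least nine tenths of all $S$ are suitable for~$h$. So we can successively choose disjoint tuples $S_1,\dots,S_m$ without bad vertices, with $S_h$ suitable for~$h$, such that $S_1z_1S_2z_2\dots S_mz_m$ is a blue tight cycle.

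Every other bad vertex $v$ lies in at least $\delta n^{k-1}$ red edges. By~\eqref{eq:box}, we can greedily choose red tight paths $svs'$ on $2k-1$ vertices with $s\cup s'$ clean, disjoint from each other and from the blue cycle. Place these paths in a cyclic sequence of length $n-km$, separated by at least $k$ free positions. Label the free positions in any way that gives the correct totals, and apply Proposition~\ref{prop:fill} to this sequence together with the blue cycle.
\end{proof}

\subsection{Layered colourings}

\begin{proof}[Proof of Lemma~\ref{lem:layered} for layered colourings]
Represent the set from the definition of a layered colouring by $X\subseteq V$, and put $Y=V\setminus X$. Thus $|X|=(\tau/k+o(1))n$ with $1\le\tau\le k-1$. Let $[a,b]\subseteq[0,k]$ be the maximal interval of integers containing $\lfloor\tau\rfloor$ such that, for each $j\in[a,b]$, all but $o(n^k)$ edges of type $j$ have colour~$\chi_j$. Then
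\[
a\le\lfloor\tau\rfloor-1\quad\text{and}\quad b\ge\lceil\tau\rceil+1.
\]
If $a>0$, then $\Omega(n^k)$ edges of type $a-1$ have colour~$\chi_a$. If $b<k$, then $\Omega(n^k)$ edges of type $b+1$ have colour~$\chi_b$. Let $\cD$ be the set of edges that have some type $j\in[a,b]$ but not colour~$\chi_j$.

We record how a vertex $v$ can be used by a \emph{profile}~$\pi_v$. This is a function to $\{\text{red},\text{blue}\}$ from a set of integers that contains $[a,b-1]$ and is contained in $[0,k-1]$. We say that $v$ is \emph{flexible at $j$} if $\pi_v(\ell)=\chi_j$ for all $\ell\in\{j-1,j\}\cap[0,k-1]$.

\begin{claim}\label{cl:frames}
There is a set $Z$ of $o(n)$ vertices, containing all bad vertices, such that each $v\in Z$ has a profile $\pi_v$ and a clean set $F_v$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The sets $F_v$ are disjoint from each other and from~$Z$.
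\item For each sequence of $2k-2$ letters $X$ and~$Y$, there is a sequence of distinct vertices of~$F_v$, lying in the indicated sets, such that any $k-1$ consecutive ones of type $\ell$ form an edge of colour $\pi_v(\ell)$ with~$v$, whenever $\pi_v(\ell)$ is defined.
\item There are distinct $v_a,v_b\in Z$ that are flexible at $a$ and at~$b$, respectively.
\end{enumerate}
\end{claim}

\begin{proofclaim}
We will choose $v_a\in Y$ and $F_{v_a}$ so that $F_{v_a}+v_a$ is clean. We can then put $\pi_{v_a}(\ell)=\chi_\ell$ for $\ell\in[a,b-1]$. If $a=0$, then any such choice with $2k$ vertices of $F_{v_a}$ in each of $X$ and $Y$ will do.

If $a>0$, then $\Omega(n^k)$ tuples in $X^{a-1}\times Y^{k-a+1}$ have colour~$\chi_a$. By~\eqref{eq:box}, we can find a $2k$-box in this set and $2k$ additional vertices of~$X$, all distinct, whose union is clean. Let $v_a$ be a vertex of the last part, and let $F_{v_a}$ consist of the other $k-1$ parts and the additional vertices. Given a sequence of letters, take the vertices for the letters $X$ from the $a-1$ parts in $X$ in cyclic rotation (or from the additional vertices if $a=1$). Take those for the letters $Y$ from the $k-a$ remaining parts in $Y$ in cyclic rotation. Any $k-1$ consecutive vertices of type $a-1$ then meet each of these $k-1$ parts once. So we can put $\pi_{v_a}(a-1)=\chi_a$. We find $v_b\in X$ and $F_{v_b}$ symmetrically, on new vertices.

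Let $Z$ consist of $v_a$, $v_b$ and the bad vertices. For each bad vertex $v$ in turn, take a clean set of unused vertices with a large constant number of vertices in each of $X$ and~$Y$. By the product Ramsey theorem, it contains a set $F_v$ with $2k$ vertices in each of $X$ and $Y$ such that, for $(k-1)$-sets $S\subseteq F_v$, the colour of $S+v$ depends only on the type of~$S$. This defines $\pi_v$ on all of $[0,k-1]$.
\end{proofclaim}

The problem can now be expressed in terms of words. A \emph{word of colour $\chi$} is a cyclic sequence of length $0$, $k$ or at least~$2k$, whose entries are letters $X$ and $Y$ and distinct vertices of~$Z$, such that
\begin{itemize}
\item any two of these vertices are at distance at least~$3k$;
\item if a window contains no vertex and $j$ letters~$X$, then $j\in[a,b]$ and $\chi_j=\chi$;
\item if a window contains $v\in Z$ and $\ell$ letters~$X$, then $\pi_v(\ell)=\chi$.
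\end{itemize}

\begin{claim}\label{cl:words}
Suppose that two words have total length~$n$ and together contain each vertex of $Z$ exactly once and exactly $|X\setminus Z|$ letters~$X$. Then $V$ can be partitioned into two tight cycles that have the colours of these words.
\end{claim}

\begin{proofclaim}
For each $v\in Z$, replace the $k-1$ letters on either side of $v$ by vertices of $F_v$ as in Claim~\ref{cl:frames}(b). (In a word of length $k$ there are only $k-1$ letters to replace.) All windows containing $v$ become edges of the required colour. Every window that avoids $Z$ still contains a letter, and its vertices come from a single set~$F_v$. Now apply Proposition~\ref{prop:fill}.
\end{proofclaim}

We build words from the classical mechanical words. For $0\le j<k$ and $N\ge2k$, let $W(j,N)$ be the cyclic sequence with positions $0,\dots,N-1$ whose letter at position $h$ is $X$ if $\lfloor(h+1)j/k\rfloor>\lfloor hj/k\rfloor$, and $Y$ otherwise. It has $\lfloor jN/k\rfloor$ letters~$X$, and the letter at position~$0$ is~$Y$. Each window avoiding position~$0$ has exactly $j$ letters~$X$, and if $k$ divides~$N$, then so does every window. In general, the window made of the last $s$ and the first $k-s$ positions has
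\[
\left\lfloor\frac{jN}{k}\right\rfloor-\left\lfloor\frac{j(N-s)}{k}\right\rfloor+j-\left\lceil\frac{js}{k}\right\rceil\in\{j-1,j\}
\]
letters~$X$. So if $j\in[a,b]$, then placing a vertex that is flexible at $j$ in position~$0$ gives a word of colour~$\chi_j$.

Say that $v\in Z$ \emph{acts as $X$ at $j$} if $\pi_v(j-1)=\chi_j$, and \emph{acts as $Y$ at $j$} if $\pi_v(j)=\chi_j$. In a part of a word where all windows have $j$ letters~$X$, such a vertex can replace a letter $X$ or~$Y$, respectively. If this part has $\Omega(n)$ copies of the relevant letter, then there is room for any $o(n)$ such vertices at distance at least $3k$ from each other.

\begin{claim}\label{cl:redblue}
Let $j=\lfloor\tau\rfloor$. If $k$ divides~$n$, or if some $f\in Z$ is flexible at~$j$, then $V$ can be partitioned into a red and a blue tight cycle.
\end{claim}

\begin{proofclaim}
The first word will be $W(j,N)$, for some $N=\Omega(n)$ with $N\equiv n\pmod k$. If $k$ does not divide~$n$, we place $f$ in position~$0$. Let $Z_0$ be the set of vertices of $Z$ that act neither as $X$ nor as $Y$ at~$j$. Every other vertex of $Z$ that has not been placed replaces a suitable letter of the first word. Let $p$ be the sum of $|X\setminus Z|$ and the number of these vertices that replace a letter~$X$. Put
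\[
\Delta=p-\lfloor jn/k\rfloor=(\tau-j)n/k+o(n).
\]
Each $v\in Z_0$ has $\pi_v(j-1)=\pi_v(j)=\chi_{j-1}=\chi_{j+1}$, so it acts as $X$ at $j+1$ and as $Y$ at $j-1$. These vertices go into the second word, which will have colour~$\chi_{j+1}$. By Claim~\ref{cl:words}, it suffices that, before any replacements, the total number of letters $X$ is $p$ plus the number of vertices of $Z_0$ that will replace a letter~$X$. In each case below, $N$ is $n$ minus the length of the second word, and $N=\Omega(n)$ since $\tau-j<1$.

\medskip\noindent\textbf{Case A: either $\tau>j$, or $|Z_0|\le1$ and $\Delta\ge0$.}
Take $(X^{j+1}Y^{k-j-1})^t$ with $t=\Delta+|Z_0|$, and let the vertices of $Z_0$ replace letters~$X$. There is room for them, since $t=\Omega(n)$ if $\tau>j$, and $t\ge|Z_0|$ otherwise. The number of letters $X$ is $\lfloor jn/k\rfloor+t=p+|Z_0|$.

\medskip\noindent\textbf{Case B: $\tau=j$, $|Z_0|\le1$ and $\Delta<0$.}
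Take $(X^{j-1}Y^{k-j+1})^t$ with $t=-\Delta\ge1$, and let the vertex of $Z_0$, if there is one, replace a letter~$Y$. The number of letters $X$ is $\lfloor jn/k\rfloor-t=p$.

\medskip\noindent\textbf{Case C: $\tau=j$ and $|Z_0|\ge2$.}
Let $M=X^{j-1}Y^{k-j-1}$. Choose integers $t_+,t_-=(1+o(1))n/(4k)$ with $t_+-t_-=\Delta+|Z_0|-1$, and take
\[
(XXM)^{t_+}(YYM)^{t_-}.
\]
Let two vertices of $Z_0$ replace the first letter of the first block $XXM$ and the first letter of the first block $YYM$. Every window containing one of them has $j-1$ or $j$ letters~$X$, and every other window has $j-1$ or $j+1$. So this is a word of colour~$\chi_{j+1}$. The other vertices of $Z_0$ replace letters $X$ in the blocks $XXM$. The number of letters $X$ is $\lfloor jn/k\rfloor+t_+-t_-=p+|Z_0|-1$, as required.
\end{proofclaim}

Claim~\ref{cl:redblue} gives the partition into a red and a blue tight cycle when $k$ divides~$n$. For the paths, add a new vertex $f$ to $Y$ and give all edges containing $f$ the colour~$\chi_{\lfloor\tau\rfloor}$. The new colourings satisfy our assumptions with the same $\tau$, $a$ and~$b$. The vertex $f$ is bad and its profile is constant, so it is flexible at~$\lfloor\tau\rfloor$. Claim~\ref{cl:redblue} gives a partition into a red and a blue tight cycle, with $f$ on a cycle of linear length. Deleting $f$ gives the two paths.

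It remains to partition $V$ into two monochromatic tight cycles. By Claim~\ref{cl:redblue}, we may assume that if $\tau$ is an integer, then no vertex of $Z$ is flexible at~$\tau$. Choose integers $a\le j_1<\tau<j_2\le b$ and distinct vertices $f_1,f_2\in Z$ that are flexible at $j_1$ and at $j_2$, respectively, with $j_2-j_1$ as small as possible. Such a choice exists by Claim~\ref{cl:frames}(c).

Every $v\in Z\setminus\{f_1,f_2\}$ acts as $Y$ at $j_1$ or as $X$ at~$j_2$. Indeed, otherwise $\pi_v(j_1)\ne\chi_{j_1}$ and $\pi_v(j_2-1)=\chi_{j_2-1}$. Let $j\ge j_1$ be minimal with $\pi_v(j)=\chi_j$. Then $j_1<j<j_2$ and $\pi_v(j-1)=\chi_j$, so $v$ is flexible at~$j$. As $j\ne\tau$, we could use $v$ instead of $f_1$ or~$f_2$, contrary to minimality.

Let the first word be $W(j_1,n-N)$ with $f_1$ in position~$0$. Let the second be $W(k-j_2,N)$ with the letters $X$ and $Y$ exchanged and $f_2$ in position~$0$. These are words of colours $\chi_{j_1}$ and~$\chi_{j_2}$, and together they have
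\[
g(N)=\lfloor j_1(n-N)/k\rfloor+\lceil j_2N/k\rceil-1
\]
letters~$X$. Each other vertex of $Z$ will replace a letter $Y$ of the first word or a letter $X$ of the second. Let $p$ be the sum of $|X\setminus Z|$ and the number of vertices of the latter kind, so $p=(\tau/k+o(1))n$. As a function on $\{0,\dots,n\}$, $g$ changes by at most~$1$ at each step, and $g(0)<p<g(n)$. Hence $g(N)=p$ for some~$N$. For this value,
\[
N=\left(\frac{\tau-j_1}{j_2-j_1}+o(1)\right)n,
\]
so both words have linear length. Since $j_1<k$ and $j_2>0$, there is room for all the replacements, and Claim~\ref{cl:words} completes the proof.
\end{proof}

\section{\texorpdfstring{Proofs of Theorem~\ref{thm:main} and Proposition~\ref{prop:lower}}{Proofs of the main results}}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By deleting at most $k-1$ vertices, it suffices to prove (ii) when $k$ divides~$n$. Suppose that there are arbitrarily large counterexamples to (i), to (iii), or to this case of~(ii), and take a sequence of them as $H_1,H_2,\dots$. A partition into a red and a blue tight cycle gives all three statements. So each outcome of Lemma~\ref{lem:structure} leads to a contradiction, by Lemma~\ref{lem:central} or Lemma~\ref{lem:layered}.
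\end{proof}

For the lower bound we perturb a parity colouring at a few vertices, in the spirit of~\cite[Proposition~1.1]{LP1}.

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $c=\lfloor k/3\rfloor$, so $k>3c$. Take $V=X\cup Y$ with $n=|V|$ large, $|X|\equiv|Y|\equiv c\pmod{k!}$ and $k|X|=(2c+1/2+o(1))n$. Let $Z\subseteq Y$ with $|Z|=c$. Give each edge of type $j$ the colour~$\chi_j$, except that the edges of type~$0$ that meet $Z$ are blue.

Consider a monochromatic tight cycle on $N>k$ vertices. One possibility is that all its edges have the same type $j\ne1$, and we then say that it has \emph{kind~$j$}. A cycle of kind~$0$ avoids~$Z$. For $2\le j<k$, since $k$ is prime, a cycle of kind $j$ has $js$ vertices in $X$ and $(k-j)s$ vertices in~$Y$, for some integer~$s$. The only other possibility is that the cycle is blue and all its edges have type~$1$, apart from $u\le kc$ edges of type~$0$. We then say that it has \emph{kind~$1$}. It has $(N-u)/k$ vertices in~$X$.

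Suppose that a red and a blue tight cycle are disjoint and leave $\ell<c$ vertices uncovered. By the size of~$X$, both have linear length, and their kinds satisfy $j\le2c<j'$. We have $(j,j')\ne(1,k)$, since both these kinds are blue. If $(j,j')=(0,k)$, then $Z$ is uncovered. If $j=0$ and $j'<k$, then the number of covered vertices of $X$ is a multiple of $j'>c$. If $j\ge2$ and $j'=k$, then the number of covered vertices of $Y$ is a multiple of $k-j>c$. If $j\ge2$ and $j'<k$, then $k$ divides $n-\ell$, while $n\equiv2c\pmod k$. In each of these cases $\ell\ge c$, a contradiction.

So $j=1$ and $j'<k$. Let the cycle of kind $j'$ have $ks$ vertices, and let $x\le\ell$ vertices of $X$ be uncovered. Counting the vertices of $X$ on the other cycle gives $k(|X|-x-j's)=n-\ell-ks-u$. Since $k(j'-1)$ divides~$k!$, it follows that
\[
(k-2)c-kx+\ell+u\equiv0\pmod{k(j'-1)}.
\]
The left-hand side is at least $(k-2)c-(k-1)(c-1)>0$ and less than $2kc\le k(j'-1)$, which is impossible.
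\end{proof}

We remark that our argument gives no explicit bound on~$n_0$. In particular, Stein's conjecture remains open for small~$n$ when $k\ge4$, and we do not know whether Theorem~\ref{thm:main}(i) holds for all $n$ if sets of at most $k$ vertices count as cycles. We have also not determined the smallest possible number of uncovered vertices in Theorem~\ref{thm:main}(ii). For large $n$ and prime $k\ge5$, it lies between $\lfloor k/3\rfloor$ and $k-1$.

\end{document}
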